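# The Menshov–Rademacher inequality under rearrangement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every orthonormal system of $N$ functions has an ordering whose maximal partial sum operator has $L^2$ norm at most $(\log N)^{1/2+o(1)}$. We also construct systems for which this norm is at least a fixed power of $\log N$ in every ordering. Thus Bourgain's $\log\log N$ theorem for bounded systems fails for general systems. Finally, we show that $\log^\alpha n$ is a Weyl multiplier for every rearrangement of the trigonometric or Walsh system if and only if $\alpha\ge2$. This determines the exponent in a problem posed by Ul'yanov in 1964.

## 1. Introduction

For a finite sequence of functions on a probability space, write $\mathcal M(f_j)=\max_m|\sum_{j\le m}f_j|$. The Menshov–Rademacher inequality states that orthogonal functions $f_1,\dots,f_N$ satisfy
$$\|\mathcal M(f_j)\|_2\le C\log (N+1)\Big(\sum\|f_j\|_2^2\Big)^{1/2}.\tag{1}$$
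A positive nondecreasing sequence $w(n)$ is a *Weyl multiplier* for an orthonormal system (ONS) $(\phi_n)$ if $\sum a_n\phi_n$ converges almost everywhere whenever $\sum|a_n|^2w(n)<\infty$. By the Menshov–Rademacher theorem, $\log^2n$ is always one.

### The best ordering of an arbitrary system

Define
$$G(N)=\sup_{(\phi_n)}\ \min_{\pi}\ \sup_{\|a\|_2\le1}\|\mathcal M(a_n\phi_{\pi(n)})\|_2 ,$$
where $(\phi_n)$ ranges over real ONS of size $N$ and $\pi$ over permutations. Garsia [Ga] conjectured that $G$ is bounded. This is the finite form of Kolmogorov's rearrangement problem. The following results are known.

- Bourgain [B1] obtained an ordering with norm $O_A(\log\log N)$ when $|\phi_n|\le A$. He noted that a uniform $L^p$ bound with $p>2$ suffices.
- M. Lewko [Le] recently answered the questions of Garsia and Kolmogorov negatively, and showed that Bourgain's bound is sharp for bounded systems.
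- A. Lewko and M. Lewko [LL] showed that boundedness is not needed if permutations are replaced by orthogonal matrices. The span of any ONS has an orthonormal basis for which even the square variation, which dominates $\mathcal M$, has norm $O(\sqrt{\log\log N})$.

For permutations of general systems, the best bounds known to me were $c\log\log N\le G(N)\le C\log N$. We show that neither gives the true order.

**Theorem A.** *For all large $N$,*
$$c(\log N)^{1/31}\le G(N)\le C(\log N)^{1/2}(\log\log N)^{3/2}.$$
*Moreover, every infinite ONS has a rearrangement for which $\log n\,(\log\log n)^3$ is a Weyl multiplier.*

In particular, the theorem of [LL] fails by a power of $\log N$ if one insists on permutation matrices.

### The worst ordering of the trigonometric system

Ul'yanov [U] asked for the optimal $w$ that is a Weyl multiplier for every rearrangement of the trigonometric system, or of the Walsh system. It was known that $\log^2n$ works and that no $w=o(\log n)$ does. The latter result is due to Bochkarev and Nakata for the Walsh system and to Karagulyan [K1] for the trigonometric system; see [K1, K2] for the history.

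Karagulyan [K1] also showed that (1) is sharp in $L^2$ norm for rearranged exponentials, and [Le] contains the Walsh analogue. Divergence, however, requires a lower bound in measure. There the best bound was $\sqrt{\log N}$, and Karagulyan asked whether this is the true order of the weak $L^2$ norm. It is not.

**Theorem B.** *Let $(e_n)_{n\ge0}$ be the system $e^{2\pi inx}$ or the Walsh–Paley system. For large $N$ there are a permutation $\sigma$ of $\{0,\dots,N-1\}$ and complex coefficients with $\|a\|_2\le1$ such that*
$$\mathcal M(a_ne_{\sigma(n)})\ge c\,\frac{\log N}{\log\log N}$$
*outside a set of measure $o(1)$. Moreover, the infinite system has a rearrangement, preserving dyadic blocks, such that for every nondecreasing*
$$w(n)=o\big((\log n/\log\log n)^2\big)$$
*some series in this order with $\sum|a_n|^2w(n)<\infty$ diverges almost everywhere.*

Taking $w=\log^{3/2}n$ shows that the condition $\sum 1/(nw(n))<\infty$ does not ensure unconditional almost everywhere convergence for these systems. For the Haar system, Ul'yanov showed that it does.

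Theorem B also improves the lower bound in measure for Kolmogorov's problem, which is $\sqrt{\log\log N}$ in [Le].

**Corollary C.** *For large $N$ there is a $\{\pm1\}$-valued ONS of size $N$ such that, in every ordering, some complex coefficients with $\|a\|_2\le1$ give $\mathcal M\ge c\log\log N/\log\log\log N$ on a set of measure at least $1/3$.*

Some gaps remain. We do not determine the exponent of $\log N$ in $G(N)$, and the lower bound in Theorem A is in $L^2$ norm only. Theorem B leaves a factor $(\log\log n)^2$ in Ul'yanov's problem.

Throughout, $c$ and $C$ are positive absolute constants and $[n]=\{1,\dots,n\}$. The three sections below are independent, and notation is local to each.

## 2. Proof of Theorem B

**Lemma 1.** *Let $L\ge2$ and let $q\in[L^2,2L^2]$ be a prime power. There is a sequence of $(q+1)^L$ functions $U_{\mathbf j}$ on the group $\mathbb F_q^{2L}$, with pairwise disjoint Fourier supports, such that $\sum\|U_{\mathbf j}\|_2^2\le1$ and $\mathcal M(U_{\mathbf j})\ge L/26$ with probability at least $1-3/L$.*

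*Proof.* Let $\ell_0,\dots,\ell_q$ be the lines through the origin in $\mathbb F_q^2$. Put $\zeta=e^{2\pi i/(q+1)}$ and
$$u_j=\zeta^j\big(1_{\ell_j}-1/q\big).$$
The Fourier support of $u_j$ consists of the nontrivial characters that are trivial on $\ell_j$. These supports are disjoint, since two distinct lines span the plane. Also $\sum\|u_j\|_2^2=1-q^{-2}$. At a nonzero point of $\ell_y$,
$$u_y=(1-1/q)\zeta^y,\qquad \sum_{j<y}u_j=\zeta^y\,\frac{1-\zeta^{-y}}{q(1-\zeta)},\qquad \sum_{j=0}^qu_j=\zeta^y.\tag{2}$$

Set $U_{\mathbf j}(x_1,\dots,x_L)=\prod_ku_{j_k}(x_k)$ and order the indices $\mathbf j$ lexicographically. The Fourier supports are disjoint, and the squared norms sum to at most $1$.

Suppose that $x_k\in\ell_{y_k}\setminus\{0\}$ for every $k$. Split the indices $\mathbf j<\mathbf y$ according to the first position $k$ with $j_k\ne y_k$. By (2),
$$\sum_{\mathbf j<\mathbf y}U_{\mathbf j}(x)=\frac{\zeta^{y_1+\dots+y_L}}{q(1-\zeta)}\sum_{k=1}^L(1-1/q)^{k-1}(1-\zeta^{-y_k}).$$
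We have $|q(1-\zeta)|\le2\pi$ and $(1-1/q)^{k-1}\ge1/2$. Taking the real part of the last sum gives
$$\mathcal M(U_{\mathbf j})(x)\ge\frac1{4\pi}\sum_{k=1}^L\big(1-\operatorname{Re}\zeta^{y_k}\big).$$
All $x_k$ are nonzero with probability at least $1-L/q^2$. Conditionally on this event, the $y_k$ are independent and uniform, so the sum has mean $L$ and variance $L/2$. By Chebyshev's inequality it is at least $L/2$ with probability at least $1-2/L$. ∎

**The Walsh system.** Take $q$ to be a power of $2$. The characters of $\mathbb F_q^{2L}$ can be identified with the first $q^{2L}=\exp(O(L\log L))$ Walsh functions. List the characters of each $U_{\mathbf j}$ consecutively, and give unused characters coefficient zero. Taking $L=\lfloor c\log N/\log\log N\rfloor$ proves the finite assertion.

**The trigonometric system.** Take $q$ prime. We transfer the example by step functions, as in [K2]. The function
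$$g_\xi(x)=\exp(2\pi i\xi\lfloor qx\rfloor/q)$$
on $\mathbb T$ has spectrum in $\xi+q\mathbb Z$ and total variation at most $2q$. Hence $\sum_{|n|>H}|\hat g_\xi(n)|^2\le2q^2/H$.

It follows that the functions $U_{\mathbf j}(\lfloor qx\rfloor)$ on $\mathbb T^{2L}$ have disjoint spectra. Truncate their Fourier series to $[-H,H]^{2L}$, with $H=L^{10}$, obtaining polynomials $V_{\mathbf j}$. The errors are orthogonal, and their squared norms sum to at most $4Lq^2/H\le16L^{-5}$. By (1), their maximal function has $L^2$ norm $o(1)$. Therefore $\mathcal M(V_{\mathbf j})\ge L/27$ outside a set of measure $o(1)$.

Put $R=2H+1$ and restrict the $V_{\mathbf j}$ to the circle
$$x^0+\theta(1,R,\dots,R^{2L-1}),\qquad\theta\in\mathbb T.$$
Distinct frequencies in $[-H,H]^{2L}$ become distinct integers in an interval of length $R^{2L}=\exp(O(L\log L))$. Norms and disjointness of spectra are therefore preserved. By Fubini's theorem, for some $x^0$ the lower bound holds outside a set of $\theta$ of measure $o(1)$. Translate the frequencies and conclude as in the Walsh case.

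**Infinite series.** Both systems satisfy $e_{2^s+n}=e_{2^s}e_n$ for $0\le n<2^s$. We can therefore order each block $[2^s,2^{s+1})$ so that some coefficients, with square sum $O((\log s/s)^2)$, give a maximal function at least $1$ on a set $E_s$ of measure $1-o(1)$.

Given $w$, keep these coefficients for an infinite set of $s$ along which $\sum w(2^{s+1})(\log s/s)^2<\infty$. Set all other coefficients to zero. Almost every point lies in infinitely many of the chosen sets $E_s$, and there the series diverges. ∎

**Proof of Corollary C.** We use the following result from [Le, §4.2]. Fix an ordering of $\mathbb F_2^s$, let $m=2^s$, and let $d\ge Cm^2\log m$. Then there is a permutation $\sigma$ of $\mathbb F_2^d$ such that, for every ordering $\tau$ of $\mathbb F_2^d$, an injective affine image of the fixed ordering is a subsequence of $\tau$ or of $\sigma\circ\tau$.

Apply this to the Walsh ordering of Theorem B, with $d=\lfloor\log_2N\rfloor$ and $m\asymp d^{1/3}$. Take two copies of $\mathbb F_2^d$, each of measure $1/2$. Let $\phi_u$ be the character indexed by $u$ on the first copy and by $\sigma(u)$ on the second. Injective affine changes of frequency preserve the distribution of $\mathcal M$, so the desired bound holds on a set of measure $1/2-o(1)$. Add independent random signs to reach size $N$. ∎

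## 3. The upper bound in Theorem A

We combine Maurey's empirical method with a smoothness argument in the spirit of Bourgain [B2] and Talagrand [T]. Let $(\phi_n)_{n\le N}$ be a real ONS, with $N$ large, and put $\Lambda=\log N$.

**Lemma 2.** *Let $K$ be an integer with $\sqrt\Lambda\le K\le5\Lambda$, and fix labels $\tau_n\in[2^K]$. Let $S\subset[N]$ contain each index independently with probability $\delta=2^{-K}$. With probability at least $1-N^{-10}$, every $a$ supported on $S$ satisfies*
$$\Big\|\max_j\Big|\sum_{\tau_n\le j}a_n\phi_n\Big|\Big\|_2\le C\sqrt{\Lambda\log\Lambda}\,\|a\|_2 .$$

*Proof.* Give $\mathbb R^{2^K}$ the $\ell^K$ norm, which lies between the maximum norm and twice that norm. Let $X$ be the $L^2$ space of functions with values in this space. Put $v_n=(\phi_n1_{\tau_n\le j})_j\in X$, so that $1\le\|v_n\|\le2$. We use three facts.

(a) By (1) and duality, $\sum_nh(v_n)^2\le CK^2$ for every $h\in X^*$ with $\|h\|\le1$.

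(b) For independent random signs, $\mathbb E\|\sum_{i\le p}\pm v_{n_i}\|\le4\sqrt p$, even if indices repeat. This is Doob's $L^2$ inequality applied at each point of the probability space.

(c) Let $h_x$ be the norming functional of $x\in X$, with $h_0=0$. Then
$$\|x+y\|^2\le\|x\|^2+2\|x\|h_x(y)+K\|y\|^2 .$$
Indeed, the second derivative of $\|\cdot\|_{\ell^K}^2$ in direction $y$ is at most $2(K-1)\|y\|_{\ell^K}^2$. Apply Taylor's formula pointwise and integrate.

*The good event.* Let $\mathcal H_p$ consist of the functionals $h_x$ for which $x=\sum a_nv_n$ has at most $p$ nonzero coefficients, all integers of modulus at most $N^3$. Then $|\mathcal H_p|\le N^{5p}$. We claim that, with probability at least $1-N^{-10}$,
$$\#\{n\in S:|h(v_n)|>\delta^{1/5}m^{-1/2}\}<m\tag{3}$$
for all $p\ge1$, all $h\in\mathcal H_p$ and all integers $m\ge100p\Lambda/K$.

By (a), at most $CK^2\delta^{-2/5}m$ indices in $[N]$ exceed the threshold. So (3) fails for a given $h$ and $m$ with probability at most $(eCK^2\delta^{3/5})^m\le\delta^{m/2}$. Summing over $m$, $h$ and $p$ proves the claim. From now on assume (3), and assume $S\ne\emptyset$.

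*Coefficients of equal size.* Let $B\ge1$ be the maximum of $|T|^{-1/2}\|\sum_{n\in T}\pm v_n\|$ over all signs and all nonempty $T\subset S$. Then
$$\sum_{n\in T'}|h(v_n)|\le B|T'|^{1/2}\qquad(T'\subset S,\ \|h\|\le1).\tag{4}$$
We show that
$$B^2\le C\Lambda/K.\tag{5}$$

Take an extremal set $T$ and extremal signs. Put $m=|T|$ and $y=m^{-1}\sum_T\pm v_n$, so that $\|y\|=B/\sqrt m\le 2$. Sample $p=\lceil1024m/B^2\rceil\le2048m/B^2$ of these signed vectors independently. By symmetrization and (b), some sample average $y'$ satisfies
$$\|y-y'\|\le8/\sqrt p\le\|y\|/4.$$
The functional $h=h_{py'}$ lies in $\mathcal H_p$ and satisfies $h(y)\ge\|y\|/2$. Hence $\sum_T|h(v_n)|\ge B\sqrt m/2$.

Put $m'=\lceil m/16\rceil$. If $m'<100p\Lambda/K$, then (5) follows at once. Otherwise, bound the $m'-1$ largest terms by (4) and the rest by (3). This gives $B\sqrt m/2\le B\sqrt m/4+4\sqrt m$. So $B\le16$, and (5) holds again.

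*General coefficients.* It suffices to treat integer coefficients of modulus at most $N^3$. Indeed, if $\|a\|_2=1$, rounding $N^3a$ toward zero changes $\sum N^3a_nv_n$ by at most $2N$ in norm.

Rank the indices of $S$ by decreasing $|a_n|$, and let $T_j$ contain those with rank in $[2^j,2^{j+1})$. Put
$$y_j=\sum_{n\in T_j}a_nv_n,\qquad\alpha_j=2^{j/2}\max_{T_j}|a_n| .$$
There are $O(\Lambda)$ values of $j$, and $\sum\alpha_j^2\le2\|a\|_2^2$. By convexity, $\|y_j\|\le B\alpha_j$.

Let $g=\lceil4\log_2\Lambda\rceil$, and let $x_j$ be the sum of the $y_i$ with $i<j$ and $i\equiv j\pmod g$. If $x_j\neq0$, then $h=h_{x_j}$ lies in $\mathcal H_p$ with $p=2^{j-g+1}$. Put $m=\lceil100p\Lambda/K\rceil\le2^{j+1}\Lambda^{-3}$. Apply (4) to the $m-1$ largest values of $|h(v_n)|$ on $T_j$, and (3) to each of the others. Since $B\le C\Lambda^{1/4}$,
$$\sum_{T_j}|h(v_n)|\le B\sqrt m+\delta^{1/5}\sum_{i\le2^j}i^{-1/2}\le2^{j/2}/\Lambda .$$
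Thus $|h_{x_j}(y_j)|\le\alpha_j/\Lambda$.

Fix a residue class modulo $g$. Within this class, let $A^2=\sum\alpha_j^2$ and $Z=\max\|x_j+y_j\|$. Telescoping (c) and using (5), we get
$$Z^2\le2Z\Lambda^{-1}\sum\alpha_j+KB^2A^2\le CZA+C\Lambda A^2 .$$
Hence $Z\le C\sqrt\Lambda A$. Summing over the $g$ classes and applying Cauchy–Schwarz proves the lemma. ∎

**The ordering.** Order the functions by independent uniform variables $t_n\in[0,1)$. Put $K_r=2^r\lceil\sqrt\Lambda\rceil$, and let $R=O(\log\Lambda)$ be least with $K_R\ge3\log_2N$.

For each $r<R$ and each dyadic interval $I$ of length $2^{-K_r}$, apply Lemma 2 to $S_I=\{n:t_n\in I\}$. As labels use the integers formed by the binary digits of $t_n$ in positions $K_r+1,\dots,2K_r$. These labels are independent of $S_I$. There are at most $2N^3$ intervals in all. So, with positive probability, the conclusion of the lemma holds for all of them, and no two $t_n$ share a dyadic interval of length $2^{-K_R}$.

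Every partial sum then has the form $\sum_{t_n<t}a_n\phi_n$ with $t\in2^{-K_R}\mathbb Z$. Let $t^{(r)}$ be $t$ rounded down to $2^{-K_r}\mathbb Z$. By (1), the maximum of the sums over $t_n<t^{(0)}$ has norm at most $CK_0\|a\|_2$.

The sum over $t^{(r)}\le t_n<t^{(r+1)}$ is one of the sums in Lemma 2 for some interval $I$ of length $2^{-K_r}$. Bound the maximum over $I$ by the square root of the sum of squares. Since these sets $S_I$ are disjoint, each $r$ contributes at most $C\sqrt{\Lambda\log\Lambda}\,\|a\|_2$. Summing over $r$ proves the upper bound for $G(N)$.

The same bound follows for complex systems. Use the real system equal to $\sqrt2\operatorname{Re}\phi_n$ and $\sqrt2\operatorname{Im}\phi_n$ on two copies of the space.

**Infinite systems.** Apply the bound to each block $2^{2^k}<n\le2^{2^{k+1}}$. Suppose that $\sum|a_n|^2\log n(\log\log n)^3<\infty$. Then the maximal functions of the blocks have square-summable norms, so they tend to zero almost everywhere. By Cauchy–Schwarz, the full block sums have summable norms, so their series converges almost everywhere. Together these facts give convergence of the rearranged series. ∎

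## 4. The lower bound in Theorem A

Large partial sums will come from a classical source: a Haar-type martingale whose binary tree is listed from left to right (see [O]). A single tree becomes harmless when it is listed level by level. We build a system containing so many approximate trees that very few orderings avoid them all.

### 4.1 Reduction to counting

Let $k$ be large and $M=2^{10k}$. Given an ONS $(\phi_n)_{n\in\mathcal N}$, call a colouring $c:\mathcal N\to[M]$ *tame* if
$$\Big\|\max_j\Big|\sum_{c(n)\le j}a_n\phi_n\Big|\Big\|_2<\frac{\sqrt k}8\|a\|_2\quad\text{for all }a\ne0 .$$

**Proposition 3.** *There is a real ONS with at most $M^{N/3}$ tame colourings, whose size $N\ge M^2$ is a power of two satisfying $\log N\le Ck^{15}\log k$.*

The lower bound follows by the two-copy argument of [Le]. Call a colouring *balanced* if its $M$ classes have equal size. There are at least $M^N/(N+1)^M>M^{2N/3}$ balanced colourings. For a random permutation $\pi$ of $\mathcal N$, the expected number of balanced $c$ for which both $c$ and $c\circ\pi$ are tame is therefore less than $1$. Fix $\pi$ for which there are none.

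On two copies of the probability space, each of measure $1/2$, let $\tilde\phi_n$ equal $\phi_n$ and $\phi_{\pi^{-1}(n)}$ respectively. This is an ONS. Cutting any ordering into $M$ equal consecutive blocks gives a balanced colouring $c$. One of $c$ and $c\circ\pi$ is not tame, so the maximal operator has norm at least $\sqrt k/(8\sqrt2)$.

Given a large $N'$, take $k=\lfloor(\log N')^{2/31}\rfloor$. Then $N\le N'$, and we can add independent signs to reach size $N'$. This proves the lower bound. It remains to prove Proposition 3.

### 4.2 Parameters

Put $\varepsilon=10^{-3}$ and
$$\rho=\frac{\varepsilon}{M+1},\qquad T=\lceil\varepsilon^{-2}\log(M+1)\rceil,\qquad\Delta=2k^2,\qquad J=T\Delta,$$
$$P=4Tk,\qquad\lambda=10\log(4M/\varepsilon),\qquad d=\lceil(8P\lambda/\varepsilon)^2\rceil .$$
Let $q$ be the least power of two with $q\ge10P\sqrt d$. Let $F$ be the smallest field of characteristic two with $|F|\ge20(J+1)q^d/\rho$. Then
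$$J=O(k^3),\qquad d=O(k^6),\qquad\log|F|=O(k^6\log k).\tag{6}$$

Let $\chi:F\to\{\pm1\}$ be a nontrivial additive character. Let $Z\subset F$ be an additive subgroup of order $q^d$, and let $B$ be its character group. The map $u\mapsto\chi(u\,\cdot)|_Z$ is a surjective homomorphism $F\to B$.

Let $\Gamma=\mathbb R/P\mathbb Z$. Give $\Gamma^d$ the Euclidean product metric and the uniform probability measure. Let $\mathcal G\subset\Gamma^d$ be the grid of spacing $P/q$. Since $|B|=|\mathcal G|$, we may fix a bijection $\beta:B\to\mathcal G$.

### 4.3 Two combinatorial lemmas

Given a colouring of $\mathcal G$, call $x\in\mathcal G$ *flexible in direction $i$* if every point of the $i$-th coordinate circle through $x$ is within distance $1$ of a grid point with the same colour as $x$.

**Lemma 4.** *For any $M$-colouring of $\mathcal G$, at most an $\varepsilon$ fraction of the pairs $(x,i)\in\mathcal G\times[d]$ are inflexible.*

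*Proof.* Suppose not. Then the points with more than $\varepsilon d/2$ inflexible directions have density at least $\varepsilon/2$. They contain a monochromatic set $A$ of density at least $\varepsilon/(2M)$.

Let $D$ be the distance to the union of the closed grid cubes centred at points of $A$. These cubes have diameter at most $0.1$. Put $g=e^{-\lambda D}$. Then $\mathbb Eg\ge\varepsilon/(2M)$, while $g\le\varepsilon/(4M)$ wherever $D>0.1$. Hence $\mathbb Eg\le2\,\mathbb E[g1_{D\le0.1}]$.

Let $o_i(x)$ be the oscillation of $g$ on the $i$-th coordinate circle through $x$. Since $g$ is Lipschitz and $|\nabla g|\le\lambda g$ almost everywhere,
$$\mathbb E\sum_io_i\le P\,\mathbb E\sum_i|\partial_ig|\le P\lambda\sqrt d\;\mathbb Eg .$$
So some $x\in\Gamma^d$ satisfies $D(x)\le0.1$ and $\sum o_i(x)\le2P\lambda\sqrt d\,g(x)$.

Apart from at most $4P\lambda\sqrt d\le\varepsilon d/2$ directions, we have $o_i(x)\le g(x)/2$. In each such direction, $D\le0.1+(\log 2)/\lambda\le0.2$ on the whole circle. Choose $x^*\in A$ within $0.2$ of $x$. The corresponding circles through $x^*$ lie within $0.5$ of $A$. Thus $x^*$ has at most $\varepsilon d/2$ inflexible directions, a contradiction. ∎

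The next lemma is a standard sampling estimate, related to the powering construction of [AGHP].

**Lemma 5.** *Let $A\subset F^n$ have density $\mu>0$. For independent uniform $\xi\in F^n$ and $\sigma\in F$, the line $\xi+F\cdot(1,\sigma,\dots,\sigma^{n-1})$ misses $A$ with probability at most $n/(\mu|F|)$.*

*Proof.* The density of $A$ on the line is $\sum\widehat{1_A}(a)\chi(a\cdot\xi)$, summed over those $a\in F^n$ with $\sum a_i\sigma^{i-1}=0$. Each $a\ne0$ occurs with probability at most $n/|F|$. The density therefore has mean $\mu$ and, by Parseval's identity, variance at most $\mu n/|F|$. Apply Chebyshev's inequality. ∎

### 4.4 The building block

For $t\in[T]$ and $0\le r\le k$ put
$$j_r=(t-1)\Delta+3r(r-1)/2,$$
suppressing $t$ from the notation. Thus $j_0=j_1=(t-1)\Delta$, $\;j_r-j_{r-1}=3(r-1)$, and $j_k<t\Delta$.

Take independent uniform random variables
$$z\in Z,\qquad x_1,\dots,x_J\in F,\qquad\zeta_{t,r,p}\in F\quad(t\in[T],\ r\in[k],\ p\in F^{j_r}).$$
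Write $x_{J+1}=z$, and let $X$ denote the collection of all these variables except $z$.

Fix $t$. Suppose we are given $w\in F^{J+1}$, elements $\sigma_1,\dots,\sigma_k\in F$, and pairs $y_1,\dots,y_k\in F^2$. For $r\in[k]$ define
$$p_r=(w_1,\dots,w_{j_{r-1}},\ \sigma_1,y_1,\dots,\sigma_{r-1},y_{r-1})\in F^{j_r},\tag{7}$$
$$Y_r=(Y_r',Y_r'')=\Big(\sum_{i=j_r+1}^{J+1}\sigma_r^{\,i-j_r-1}x_i,\ \ \zeta_{t,r,p_r}+\sum_{i\le j_r}w_ix_i\Big),$$
with the convention $0^0=1$. For $r\in[k+1]$ let
$$E_r=\{Y_m=y_m\text{ for all }m<r\}.$$

Fix all random variables except $x_{j_m+1}$ and $\zeta_{t,m,p_m}$ for $m<r$. The equations defining $E_r$ then have exactly one solution. Indeed, the equations for $Y'_{r-1},\dots,Y'_1$ determine the $x_{j_m+1}$ in turn, and the remaining equations determine the $\zeta_{t,m,p_m}$. Consequently
$$\mathbb P(E_r)=|F|^{-2(r-1)}.\tag{8}$$
For $r\le k$, this also holds conditionally on $x_{j_r+1},\dots,x_{J+1}$.

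For $r\le k$, the event $E_r$ is determined by $t$, $r$ and $p_r$, and every $p\in F^{j_r}$ has the form (7). We may therefore denote this event by $E(t,r,p)$. For $\omega\in F^J$, put $p=(\omega_1,\dots,\omega_{j_r})$ and define
$$\psi^{t,r}_\omega(X,z)=|F|^{r-1}\,1_{E(t,r,p)}\ \chi\Big(\zeta_{t,r,p}+\sum_{j_r<i\le J}\omega_ix_i\Big).$$

**Lemma 6.** *For each fixed $z$, the functions $\psi^{t,r}_\omega$, with $t\in[T]$, $r\in[k]$ and $\omega\in F^J$, are orthonormal in $X$.*

*Proof.* Consider two of them, with associated triples $(t,r,p)$ and $(t',r',p')$, where $r\ge r'$.

If the triples differ, the variable $\zeta_{t,r,p}$ enters the product only through the factor $\chi(\zeta_{t,r,p})$. This is because the two events involve only $\zeta$-variables of levels below $r$. The product therefore has mean zero.

If the triples agree, the conditional form of (8) reduces the inner product to $\mathbb E\chi(\sum_{j_r<i\le J}(\omega_i-\omega_i')x_i)$, which equals $1_{\omega=\omega'}$. ∎

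### 4.5 Finding a tree

Let $\alpha\in F^{(t-1)\Delta}$. Call $S\subset F^J$ *thick over $\alpha$* if, for at least $9/10$ of the strings $\alpha'\in F^\Delta$, the set $S$ has density at least $\rho$ among strings beginning with $\alpha\alpha'$.

Consider the complete binary tree with levels $1,\dots,k$, and write $r(v)$ for the level of a node $v$. Order its $2^k-1$ nodes so that each node follows its left subtree and precedes its right subtree.

**Lemma 7.** *Fix $t$ and $\alpha$. For each node $v$, let $S_v\subset F^J\times B$ be a set whose projection to $F^J$ is thick over $\alpha$. Then there are functions*
$$f_v=\sum_{(\omega,b)\in S_v}a_{v,\omega,b}\;b(z)\,\psi_\omega^{t,r(v)}$$
*with $\sum a_{v,\omega,b}^2\le k$ and $\mathbb E\,\mathcal M(f_v)\ge k/4$.*

*Proof.* Let $\tilde S_v\subset F^{J+1}$ be the inverse image of $S_v$ under the map $F\to B$ in the last coordinate.

*A random path.* Choose $w$ uniformly among the strings in $F^{J+1}$ that begin with $\alpha$. Independently, choose uniform $\sigma_r\in F$, $y_r=(y_r',y_r'')\in F^2$ and $\delta_r\in\{\pm1\}$ for $r\in[k]$.

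Start at the root $v_1$. Call step $r$ *successful* if some $u\in F$ satisfies
$$\Big(p_r,\ (w_{j_r+1},\dots,w_{J+1})+u(1,\sigma_r,\dots,\sigma_r^{J-j_r})\Big)\in\tilde S_{v_r}.\tag{9}$$
Let $u_r$ be the first such $u$ in a fixed ordering of $F$, or $0$ if there is none. Put
$$s_r=\delta_r\,\chi(u_ry_r'+y_r'').$$
Turn right if $s_r=1$ and left otherwise. For $r<k$ this defines $v_{r+1}$. The last turn selects the gap immediately to the right or left of $v_k$. A node $v_r$ precedes this gap exactly when $s_r=1$.

Given $(w,\sigma,y)$, the element $u_r$ depends only on $\delta_1,\dots,\delta_{r-1}$. Hence $s_1,\dots,s_k$ are independent uniform signs, independent of $(w,\sigma,y)$. In particular, $(v_r,s_r)$ is independent of $(w,\sigma,y)$.

By (7), $p_r$ is uniform among the strings of length $j_r$ beginning with $\alpha$. It is independent of $(w_i)_{i>j_r}$ and $\sigma_r$. Fix a node $v$ of level $r$. Since $j_r<t\Delta$, thickness and Markov's inequality show that, with probability at least $0.8$, the projection of $S_v$ has density at least $\rho/2$ among the extensions of $p_r$.

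In that case $\tilde S_v$ has density at least $\rho/(2q^d)$ among the extensions of $p_r$ in $F^{J+1}$. By Lemma 5 and the choice of $F$, the line in (9) then misses $\tilde S_v$ with probability at most $0.1$. Therefore
$$\mathbb P(\text{step $r$ succeeds and }s_r=1)\ge0.35 .$$
We can thus fix $w,\sigma,\delta$ so that
$$\mathbb E_y\,\#\{r:\text{step $r$ succeeds and }s_r=1\}\ge k/4.\tag{10}$$

*The functions.* Now $v_r$, $u_r$, $p_r$, $Y_r$, $E_r$ and the success of step $r$ are determined by $(y_1,\dots,y_{r-1})$. For each $r$ and each such sequence for which step $r$ succeeds, let $(\omega,b)\in S_{v_r}$ be the element given by (9) with $u=u_r$. Include in $f_{v_r}$ the term
$$\delta_r|F|^{1-r}\,b(z)\,\psi^{t,r}_\omega .$$
At a given level, different sequences give different $p_r$ and hence different $\omega$. There are $|F|^{2(r-1)}$ sequences, so each level contributes at most $1$ to the sum of squared coefficients.

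Put $W=\chi(\sum_{i\le J+1}w_ix_i)$. Since $F$ has characteristic two, the term above equals
$$W\,1_{E_r}\,\delta_r\,\chi(u_rY_r'+Y_r'').$$
As $y$ varies, the events $E_{k+1}$ partition the probability space, because the equations $y_r=Y_r$ determine $y_1,y_2,\dots$ successively. By (8), these events have equal probabilities.

On the event belonging to $y$, the only nonzero terms come from the successful steps of its path, and their values are $Ws_r$. The partial sum ending at the selected gap therefore equals $W$ times the count in (10). This proves the lemma. ∎

### 4.6 Proof of Proposition 3

**The system.** Choose a $1$-Lipschitz map $\gamma$ from $\Gamma$ to the unit sphere of $\mathbb R^{[T]\times[k]}$ with the following property. For every $(t,r)$ there is a point $\tau_{t,r}\in\Gamma$ such that $\gamma$ equals the $(t,r)$-th basis vector on $[\tau_{t,r}-1,\tau_{t,r}+1]$. This is possible because $P=4Tk$: join consecutive basis vectors by quarter circles. Set
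$$\Psi_\omega^\tau=\sum_{t,r}\gamma_{t,r}(\tau)\,\psi_\omega^{t,r}.$$
By Lemma 6, for every $z$,
$$\mathbb E_X\Psi_\omega^\tau\Psi_{\omega'}^{\tau'}=1_{\omega=\omega'}\langle\gamma(\tau),\gamma(\tau')\rangle,\qquad\langle\gamma(\tau),\gamma(\tau')\rangle\ge1-\tfrac12\operatorname{dist}(\tau,\tau')^2.\tag{11}$$

Take independent copies $X_1,\dots,X_d$ of $X$ and a single variable $z$. For $n=(\omega^1,\dots,\omega^d,b)\in\mathcal N=(F^J)^d\times B$, define
$$\phi_n=b(z)\prod_{i=1}^d\Psi_{\omega^i}^{\beta_i(b)}(X_i,z).$$
Integrating first in the $X_i$ by (11), and then in $z$, shows that this is an ONS. Its size $N=|F|^{Jd}q^d$ is a power of two and is at least $M^2$. By (6), $\log N=O(k^{15}\log k)$.

**Most indices have a thick colour.** Fix a colouring $c:\mathcal N\to[M]$. For fixed $\omega^1,\dots,\omega^d$, it induces a colouring of $\mathcal G$ through $\beta$. By Lemma 4, there is a direction $i$ in which at most $\varepsilon N$ indices are inflexible. Let $\tilde c$ equal a new symbol $*$ on those indices, and equal $c$ elsewhere.

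A *cell of type $(i,t)$* is a subset of $\mathcal N$ obtained by fixing $b$, all $\omega^{i'}$ with $i'\ne i$, and the first $(t-1)\Delta$ entries $\alpha$ of $\omega^i$. Call a value $h$ of $\tilde c$ *thick in the cell* if the set of strings $\omega^i$ in the cell with $\tilde c=h$ is thick over $\alpha$.

Choose an index uniformly, and reveal $\omega^i$ in $T$ blocks of length $\Delta$. By the chain rule for entropy, there is a $t$ for which the $t$-th block $\alpha'$ has conditional mutual information
$$I\big(\tilde c\,;\alpha'\mid\text{cell of type }(i,t)\big)\le\log(M+1)/T\le\varepsilon^2 .$$
Let $\nu$ be the distribution of $\tilde c$ in the cell, and $\nu_{\alpha'}$ its distribution when $\alpha'$ is also fixed. By Pinsker's and Jensen's inequalities, their expected total variation distance is at most $\varepsilon$. Hence
$$\mathbb E\,\nu\{h:\nu_{\alpha'}(h)<\rho\}\le\varepsilon+(M+1)\rho=2\varepsilon .$$
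A value that is not thick belongs to the displayed set for more than $1/10$ of the strings $\alpha'$. So at most $20\varepsilon N$ indices carry a value that is not thick in their cell. Allowing also for $*$, we conclude that all but at most $21\varepsilon N\le N/10$ indices have a colour in $[M]$ that is thick in their cell.

**A tame colouring has few thick colours in each cell.** Suppose that some cell has at least $2^k$ thick colours in $[M]$. Assign thick colours $h_v$ to the nodes of the tree, strictly increasing from left to right.

For $\omega\in F^J$ and $b'\in B$, let $n(\omega,b')$ be the index whose $i$-th string is $\omega$, whose last entry is $b'$, and whose other strings are those of the cell. Let $S_v$ consist of the pairs $(\omega,b')$ such that

- $c(n(\omega,b'))=h_v$, and
- $\beta(b')$ is within distance $1$ of the point obtained from $\beta(b)$ by changing its $i$-th coordinate to $\tau_{t,r(v)}$.

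By flexibility, the projection of $S_v$ contains every string of the cell with $\tilde c=h_v$. It is therefore thick over $\alpha$, and Lemma 7 supplies functions $f_v$.

Define
$$\Pi f=\mathbb E_{(X_{i'})_{i'\ne i}}\Big[f\prod_{i'\ne i}\Psi_{\omega^{i'}}^{\beta_{i'}(b)}(X_{i'},z)\Big].$$
The product has norm $1$ for every $z$. By Cauchy–Schwarz, $\|\mathcal M(\Pi g_v)\|_2\le\|\mathcal M(g_v)\|_2$ for any functions $g_v$.

For $(\omega,b')\in S_v$, the choice of $\gamma$ and (11) give
$$\Pi\phi_{n(\omega,b')}=\kappa(b')\;b'(z)\,\psi_\omega^{t,r(v)}(X_i,z),\qquad\kappa(b')=\prod_{i'\ne i}\big\langle\gamma(\beta_{i'}(b')),\gamma(\beta_{i'}(b))\big\rangle\ge\tfrac12 .$$
The inequality holds because the squared distances in the coordinates $i'\neq i$ sum to at most $1$.

Put
$$g_v=\sum_{(\omega,b')\in S_v}\kappa(b')^{-1}a_{v,\omega,b'}\,\phi_{n(\omega,b')}.$$
Then $\Pi g_v=f_v$, and $g_v$ uses only indices of colour $h_v$. The combined coefficient vector has norm at most $2\sqrt k$, whereas $\|\mathcal M(g_v)\|_2\ge k/4$. Thus $c$ is not tame.

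**Counting.** Every tame colouring can therefore be specified by the following data:

1. a pair $(i,t)$;
2. a list of $2^k$ colours for each cell of type $(i,t)$;
3. an exceptional set of at most $N/10$ indices, together with their colours;
4. for every other index, a choice from the list of its cell.

Each cell has at least $|F|\ge M$ elements. The number of tame colourings is thus at most
$$dT\cdot M^{2^kN/M}\cdot2^NM^{N/10}\cdot2^{kN}=M^{(1/5+o(1))N}\le M^{N/3}$$
for large $k$. This proves Proposition 3 and completes the proof of Theorem A. ∎
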